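\documentclass[12pt,reqno,a4paper]{amsart}
\usepackage{amssymb,amsthm}

\newtheorem{theorem}{Theorem}[section]
\newtheorem*{theorem*}{Main Theorem}
\newtheorem*{corollary*}{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{example}[theorem]{Example}

\newcommand{\Z}{\mathbb Z}
\newcommand{\F}{\mathbb F}
\newcommand{\Fb}{\overline{\mathbb F}}
\newcommand{\f}{\varphi}
\newcommand{\bG}{\mathbf G}
\DeclareMathOperator{\rk}{rk}
\DeclareMathOperator{\lcm}{lcm}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\tot}{tot}
\renewcommand{\geq}{\geqslant}
\renewcommand{\leq}{\leqslant}
\numberwithin{equation}{section}

\begin{document}
\title[Automorphisms satisfying a polynomial identity]{Finite groups admitting an automorphism of arbitrary order satisfying a polynomial identity}
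\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $\f$ be an automorphism of a finite group $G$ that has $m$ fixed points and satisfies a primitive ordered identity of degree $d$. For coprime $\f$, Moens bounded the index and the Fitting height of the soluble radical in terms of $d$ and $m$. We show, without coprimeness, that the Fitting subgroup $F_h(G)$ with $h=\lfloor\log_2d\rfloor+1$ has $(d,m)$-bounded index. One may also take for $h$ the number of prime factors of $|\f|$, and the index is $1$ if $m=1$. This proves a conjecture of Khukhro, as well as the Fitting height conjecture for a fixed-point-free automorphism of arbitrary order.
\end{abstract}

\maketitle

\section{Introduction}

Let $\f$ be an automorphism of a finite group $G$ and let $m:=|C_G(\f)|$. Following Moens \cite{moe}, we call $f(x)=a_0+a_1x+\cdots+a_dx^d\in\Z[x]$ an \emph{ordered identity} of $\f$ if
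$$g^{a_0}\cdot(g^{\f})^{a_1}\cdots(g^{\f^d})^{a_d}=1\qquad\text{for all }g\in G,$$
and we call it \emph{primitive} if $\gcd(a_0,\ldots,a_d)=1$. We ask how many terms of the Fitting series $1=F_0(G)\leq F_1(G)\leq\cdots$ are needed to reach a subgroup of bounded index.

The classic case is $f(x)=-1+x^n$ with $n=|\f|$. Write $k(n)$ for the number of prime factors of $n$, counted with multiplicity. By Hartley's theorem \cite{har}, the soluble radical $R$ has $(n,m)$-bounded index. If $\f$ is coprime, then Turull's improvement \cite{tur} of a theorem of Thompson \cite{tho} bounds the Fitting height of $R$ by $2k(n)+h_0$, where $h_0$ is the Fitting height of $C_R(\f)$. In that case Hartley and Isaacs \cite{har-isa} showed that $F_{2k(n)+1}(G)$ has $(n,m)$-bounded index. For arbitrary $\f$, it was only recently that Khukhro \cite{khu} bounded the Fitting height of $R$ in terms of $n$ and $m$. He conjectured that some subgroup of $(n,m)$-bounded index has Fitting height bounded in terms of $n$, or even of $k(n)$, alone. For prime powers $n$ this is a theorem of Hartley and Turau \cite{har-tur}.

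Now let $m=1$. Then $G$ is soluble \cite{row}, and a long-standing conjecture says that its Fitting height is at most $k(n)$. Berger \cite{ber} proved this for coprime $\f$. In general, Dade \cite{dad} obtained an exponential bound and Jabara \cite{jab} the bound $7k(n)^2$. Ercan and G\"ulo\u{g}lu \cite{erc-gul} obtained $2k(n)$ for groups of odd order. See \cite{gul-erc} for a recent account.

Two results cover all primitive identities. For $m=1$, Khukhro and Moens \cite{khu-moe} bounded the Fitting height by $2+112d^2$. For coprime $\f$, Moens \cite{moe} proved that $R$ has $(d,m)$-bounded index and Fitting height at most $8d+h_0+2$. We remove both restrictions and make the bounds logarithmic.

\begin{theorem*}
Let $G$ be a finite group with an automorphism $\f$ of order $n$ that fixes $m$ elements and satisfies a primitive ordered identity of degree $d\geq1$. Put
$$h:=\min\{\lfloor\log_2d\rfloor+1,\ k(n)\}.$$
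\begin{enumerate}
\item[\rm(a)] The index of $F_h(G)$ in $G$ is $(d,m)$-bounded.
\item[\rm(b)] If $m=1$, then $G=F_h(G)$.
\item[\rm(c)] If $\gcd(|G|,n)=1$, then the soluble radical has Fitting height at most $2\lfloor\log_2d\rfloor+h_0+3$.
\end{enumerate}
\end{theorem*}

The choice $f(x)=-1+x^n$ settles the two conjectures above.

\begin{corollary*}
If a finite group $G$ has an automorphism of order $n$ with $m$ fixed points, then $F_{k(n)}(G)$ has $(n,m)$-bounded index. If $m=1$, then $G$ has Fitting height at most $k(n)$.
\end{corollary*}

The number $k(n)$ in the corollary is best possible for every $n$. For soluble groups we prove (a) and (b) under a weaker hypothesis, under which $\lfloor\log_2d\rfloor+1$ is best possible for every $d$. For ordered identities it is best possible when $d+1$ is a power of $2$. For other $d$ it is too large by at most one, and we do not determine the exact value. Unlike the coprime bound in \cite{moe}, our bound on $|G:R|$ is not explicit, because it uses \cite{har}.

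The proof follows binomial divisors $x^e-\beta$ of the minimal polynomial of $\f$ down the Fitting series. The case $\beta=1$ produces fixed points. If $\beta\neq1$, we find such a binomial in the next lower factor, with an exponent that has more prime factors than $e$. The underlying theorem of Hall--Higman type, proved in Section~\ref{s-extra}, has exceptions. The key point, in Section~\ref{s-soluble}, is that an exception that could stop the growth of $k(e)$ also produces fixed points. Chains of groups of class two were used for such problems by Dade \cite{dad} and Turull \cite{tur}, and the use of multiplicities proportional to the dimension comes from Hartley and Isaacs \cite{har-isa}. Section~\ref{s-coprime} gives part (c), and Sections~\ref{s-simple} and~\ref{s-semi} bound $|G:R|$.

\section{Definitions and examples}

Maps act on the right. We put $A:=\langle\f\rangle$ and write $|\nu|$ for the order of $\nu\in\Fb_p^\times$. We use throughout that $\f$ has at most $m$ fixed points on every invariant section of $G$ (see \cite[Lemma~2.1]{khu}), and that it has equally many fixed points on an abelian group and on its character group.

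\begin{definition}
An operator has \emph{degree at most $d$} if its minimal polynomial does. An automorphism of $G$ has \emph{degree at most $d$} if it has degree at most $d$ on every characteristic elementary abelian section.
\end{definition}

\begin{example}
An automorphism with a primitive ordered identity of degree $d$ has degree at most $d$. The same holds for the unordered identities of \cite{moe} and for the elementary abelian identities of \cite{khu-moe}.
\end{example}

\begin{definition}
An invertible operator $y$ on a finite-dimensional space $W$ has \emph{period $e$ with density $\delta$} if there is a $y^e$-invariant subspace $W'$ such that the sum $W'+W'y+\cdots+W'y^{e-1}$ is direct and has dimension at least $\delta\dim W$. In other words, $W$ has a submodule of at least that dimension induced from $\langle y^e\rangle$.
\end{definition}

\begin{lemma}\label{l-period}
\begin{enumerate}
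\item[\rm(a)] If $y$ has period $e$, then every divisor of $e$ is a period of $y$, and $e$ is a period of $y^a$ whenever $\gcd(a,e)=1$. The density is unchanged.
\item[\rm(b)] If $V=W\oplus W\f\oplus\cdots\oplus W\f^{c-1}$ with $W\f^c=W$, and $\f^c$ has period $e$ on $W$, then $\f$ has period $ce$ on $V$ with the same density.
\item[\rm(c)] If $y_2$ has period $a$ with density $\delta_2$ and $y_1^a$ has period $a'$ with density $\delta_1$, then $y_1\otimes y_2$ has period $aa'$ with density $\delta_1\delta_2$. In particular, a period of either factor is a period of the tensor product, with the same density.
\end{enumerate}
\end{lemma}

\begin{proof}
Parts (a) and (b) are immediate. For (c), take the tensor product of the two subspaces $W'$.
\end{proof}

\begin{definition}
Let $y$ act on a vector space $X$ over $\F_p$ or $\Fb_p$, let $\nu\in\Fb_p^\times$, and let $b\geq1$ be a power of $p$. Then $\rk_{\nu,b}(X)$ is the rank of $(y-\nu)^{b-1}$ on the generalized $\nu$-eigenspace of $X\otimes\Fb_p$.
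\end{definition}

A Jordan block of size $\ell\geq b$ contributes $\ell-b+1$ to this number. It is \emph{superadditive}: $\rk_{\nu,b}(X)\geq\rk_{\nu,b}(X_0)+\rk_{\nu,b}(X/X_0)$ for every submodule $X_0$. For $\beta\in\Fb_p^\times$, let $J(e,\beta):=\Fb_p[x]/(x^e-\beta)$. The order of $x$ on this module is $e|\beta|$.

\begin{lemma}\label{l-binomial}
Let $c\geq1$, and put $c_0:=\gcd(e,c)$, $e_1:=e/c_0$ and $\beta_1:=\beta^{c/c_0}$. Let $b$ be the $p$-part of $e_1$. As a module for $y=x^c$, the module $J(e,\beta)$ is a sum of $c_0$ copies of $J(e_1,\beta_1)$. There is an eigenvalue $\nu$ of $y$ with
$$\rk_{\nu,b}(J(e,\beta))=c_0,\qquad b|\nu|=e_1|\beta_1|,\qquad c\cdot b|\nu|=\lcm(c,e|\beta|).$$
\end{lemma}

\begin{proof}
The first claim is Mackey's formula. The roots of $x^{e_1}-\beta_1$ have multiplicity $b$. They form a coset of the group of $(e_1/b)$-th roots of unity, and this coset generates a cyclic group of order $e_1|\beta_1|/b$. It therefore contains a generator $\nu$ of that group. The last equality compares two expressions for the order of $y$.
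\end{proof}

\begin{lemma}\label{l-abelian}
Let $y$ be an automorphism of a finite abelian $p$-group $M$. Given $\nu$ and $b$, there is an invariant subgroup $M^*$ with the following properties.
\begin{enumerate}
\item[\rm(a)] Every character of $M$ that is non-trivial on $M^*$ lies in a $y$-orbit of length divisible by $b|\nu|$.
\item[\rm(b)] In every $y$-invariant elementary abelian quotient $\bar M$, the image of $M^*$ has dimension at least $\rk_{\nu,b}(\bar M)$.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $\pi$ be the minimal polynomial of $\nu$ over $\F_p$. Let $M_0$ be the direct summand of $M$ made up of the composition factors annihilated by $\pi(y)$. Put $M^*:=M_0$ if $b=1$, and $M^*:=[M_0,y^{b|\nu|/p}]$ otherwise. The orbit of a non-trivial character of $M_0$ has length $|\nu|p^i$ for some $i$. If $p^i<b$, then the character is trivial on $M^*$. This gives (a). For $b>1$, the image of $M^*$ in $\bar M$ is $\bar M_0\pi(y)^{b/p}$, and $b/p\leq b-1$. This gives (b), which is clear for $b=1$.
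\end{proof}

\section{The extraspecial case}\label{s-extra}

Let $p\neq q$ be primes and let $W$ be a finite-dimensional space over $\Fb_q$. Let $E\leq\GL(W)$ be a finite $p$-group whose centre $Z$ consists of scalars, with $S:=E/Z$ elementary abelian. Let $y\in\GL(W)$ normalize $E$. Its order may be divisible by $p$ and by $q$. Commutation defines a non-degenerate, $y$-invariant, alternating form $\langle\ ,\ \rangle$ on $S$. We write $\tilde L$ for the preimage in $E$ of $L\leq S$, and we recall three standard facts.

\begin{enumerate}
\item[(F1)] If $L$ is totally isotropic, then $\tilde L$ is abelian. The \emph{weights} of $\tilde L$ on $W$ are all the characters that extend the scalar character of $Z$, and they have equal multiplicities, since $E$ permutes them transitively. So a subgroup of $\tilde L$ not contained in $Z$ is non-trivial under at least half of the weights.
\item[(F2)] If $W$ is irreducible for $E$, then $(\dim W)^2=|S|$ and a transversal of $Z$ in $E$ is a basis of $\operatorname{End}(W)$.
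\item[(F3)] If $S=S'\perp S''$ with $y$-invariant summands, then $W=W_1\otimes W_2$ and $y=y_1\otimes y_2$. Here $\tilde S'$ acts irreducibly on $W_1$, the group $\tilde S''$ acts on $W_2$, and $y_1,y_2$ induce the same automorphisms on these groups as $y$.
\end{enumerate}

The first lemma is the counting argument of Hall and Higman \cite{ha-hi}; cf.\ \cite[Section~3]{khu-moe}.

\begin{lemma}\label{l-hh}
Let $W$ be irreducible for $E$, of dimension $w$. Suppose that all $y$-orbits on $S\setminus\{0\}$ have the same length $j>1$, and that $j$ divides $w+1$. If $j<w+1$, then $y$ has period $j$ with density $1/2$. If $j=w+1$, then the minimal polynomial of $y$ is a binomial $x^j-\gamma$ divided by a linear factor, and every proper divisor of $j$ is a period with density $1/2$.
\end{lemma}

\begin{proof}
The map $v\mapsto[v,y^j]$ is a $y$-invariant homomorphism $S\to Z$. It is trivial because $S=[S,y]$. So $y^j$ is a scalar $\gamma$. Write $w=js-1$. By (F2), the centralizer of $y$ in $\operatorname{End}(W)$ has dimension $1+(w^2-1)/j=js^2-2s+1$. This dimension also equals $\sum_i(2i-1)d_i$, where $j\geq d_1\geq d_2\geq\cdots$ are the degrees of the invariant factors of $y$. Subject to $\sum d_i=w$, the sum has its unique minimum at $(j,\ldots,j,j-1)$, and that minimum is $js^2-2s+1$. So these are the degrees.

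If $s\geq2$, the $s-1$ summands of dimension $j$ give the period $j$. If $s=1$ and $j'$ is a proper divisor of $j$, then the minimal polynomial is divisible by a polynomial in $x^{j'}$ of degree $j-j'$. This gives the period $j'$.
\end{proof}

For $\nu\in\Fb_p^\times$ with minimal polynomial $\pi$ over $\F_p$, let $S_\nu$ be the $\pi$-primary component of $S$ under $y$. We call $\nu$ \emph{self-dual} if $\pi(\nu^{-1})=0$. In that case $S_\nu$ is non-degenerate. Otherwise it is totally isotropic.

\begin{proposition}\label{p-weil}
If $\rk_{\nu,b}(S)\geq1$, then $y$ has period $b|\nu|$ with density $1/2$, unless $\nu$ is self-dual, $\rk_{\nu,b}(S)=1$, and one of the following holds:
\begin{enumerate}
\item[\rm(E1)] $b=1$, and $S_\nu$ is irreducible of order $(|\nu|-1)^2$;
\item[\rm(E2)] $p=2$ and $b\geq2$.
\end{enumerate}
In these exceptional cases, $y$ has period $b|\nu|/r$ with density $1/2$ for some prime divisor $r$ of $b|\nu|$.
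\end{proposition}

\begin{proof}
We write $\pi$ for $\pi(y)$. Let $\ell\geq b$ be the largest size of a Jordan block for $\nu$. If $\nu$ is self-dual, then the adjoint of $\pi$ is $\pi$ times a unit, so that
\begin{equation}\label{e-orth}
\langle S_\nu\pi^i,S_\nu\pi^j\rangle=0\quad\text{whenever }i+j\geq\ell.
\end{equation}
The quotient $\bar S:=S_\nu/\ker\pi^{\ell-1}$ is a vector space over $\F_p(\nu)$. We first prove:

\smallskip
$(*)$ \emph{Let $\nu$ be self-dual, let $\bar S$ have dimension at least $2$, and let $\ell=1$ or $p=2$. Then there is $v\in S_\nu$ such that $v\pi^{\ell-1}$ is non-zero and orthogonal to the submodule generated by $v$.}
\smallskip

If $\pi$ has degree $2t$, then $\pi_0:=y^{-t}\pi$ is self-adjoint. So $\langle v,v'\pi_0^{\ell-1}\rangle$ is the trace of a skew-hermitian form on $\bar S$, and such a form has an isotropic line. If $\pi$ has degree $1$, then the form $\langle v,v'\pi^{\ell-1}\rangle$ on $\bar S$ is alternating, or it is symmetric and $p=2$. Its diagonal is then additive and has a non-trivial zero. This proves $(*)$.

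\emph{The case $b=1$.} Suppose that $S_\nu$ has an irreducible, totally isotropic submodule $L$. By Lemma~\ref{l-abelian} and (F1), at least half of the weights of $\tilde L$ lie in orbits of length divisible by $|\nu|$. Their weight spaces give the required period. Such an $L$ exists if $\nu$ is not self-dual. It also exists if $\ell\geq2$, by \eqref{e-orth}, and if $\ell=1$ and $S_\nu$ is reducible, by $(*)$. Otherwise $S_\nu$ is irreducible and non-degenerate of order $p^{2t}$, and $|\nu|$ divides $p^t+1$. Then (F3) and Lemma~\ref{l-hh} give the claims, with (E1) as the only exception.

\emph{The case $b>1$.} Put $s:=b/p$. Outside (E2), we find a cyclic submodule $M\leq S_\nu$ of composition length $s+1$ that is orthogonal to $L:=M\pi$. Let $M$ be generated by $v\pi^{\ell-s-1}$, where $v\pi^{\ell-1}\neq0$. Any such $v$ will do if $\nu$ is not self-dual, or, by \eqref{e-orth}, if $\ell\geq2s+1$. Otherwise $p=2$ and $\ell=b$. Then $\dim\bar S=\rk_{\nu,b}(S)\geq2$, and we take $v$ from $(*)$.

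Now $\tilde L$ is central in $\tilde M$. So $u\mapsto[u,y^{|\nu|}]$ induces a homomorphism of $\langle y\rangle$-modules $M\to\tilde L$. Its image $X$ is a cyclic $\pi$-primary module that maps onto $L$. For $z:=y^{s|\nu|}$ we have
$$I:=[\tilde M,z]=X(y^{|\nu|}-1)^{s-1}=X\pi^{s-1}\not\leq Z.$$
By (F1), at least half of the weights $\xi$ of $\tilde L$ are non-trivial on $I$. Fix such a $\xi$. Its restriction to $X$ generates a module with a Jordan block of size at least $s$ for $\nu^{\pm1}$. So the orbit of $\xi$ has length $as|\nu|$ for some integer $a$. We show that the sum of the weight spaces in this orbit has period $b|\nu|$ with density $1$.

This is clear if $p$ divides $a$. Otherwise $z$ fixes $\xi|_I$, because $z^a$ does and $z$ acts on $I$ as a $p$-element. So some $u\in\tilde M$ satisfies $\xi([u,z^a])=\xi([u,z])^a\neq1$. The element $u$ preserves the weight space $W_\xi$, and on it $u$ conjugates $z^a$ to $\omega z^a$, for a primitive $p$-th root of unity $\omega$. Thus $u$ permutes the generalized eigenspaces of $z^a$ on $W_\xi$ in orbits of length $p$. The sum over each orbit is a module tensored with the regular module of $\langle z^a\rangle/\langle z^{ap}\rangle$, so $W_\xi$ is induced from $\langle z^{ap}\rangle$. Lemma~\ref{l-period}(a),(b) gives the period $ps|\nu|=b|\nu|$.

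Finally, in case (E2) we have $\rk_{\nu,b/2}(S)\geq2$, so $b|\nu|/2$ is a period.
\end{proof}

\begin{lemma}\label{l-two}
Let $p=2$, $b\geq2$ and $\rk_{1,b}(S)\geq1$. If $y^b$ centralizes $\tilde S_1$, then $y$ has period $b$ with density $1/2$.
\end{lemma}

\begin{proof}
By Proposition~\ref{p-weil} we may assume that $\rk_{1,b}(S)=1$. Put $\pi:=y-1$ and $z:=y^{b/2}$, and take $v\in S_1$ with $v\pi^{b-1}\neq0$. In $S_1$, the line $S_1\pi^{b-1}$ is the orthogonal complement of $\ker\pi^{b-1}$. Hence
$$1=\langle v,v\pi^{b-1}\rangle=\sum_{i=0}^{b-1}\langle v,vy^i\rangle=\langle v,vz\rangle,$$
because the terms $i$ and $b-i$ are equal. The subspace $L:=S_1\pi^{b/2}$ is totally isotropic by \eqref{e-orth}. If $u$ is a preimage of $v$, then $uu^z\in\tilde L$ and $(uu^z)^z=u^zu=-uu^z$. So $z$ fixes no weight of $\tilde L$, and all orbits of weights have length $b$.
\end{proof}

\section{The soluble case}\label{s-soluble}

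In this section $G$ is soluble, and $\f$ has degree at most $d$ and at most $m$ fixed points. We put $h:=\min\{\lfloor\log_2d\rfloor+1,k(|\f|)\}$.

\begin{definition}
A \emph{pair} $(Q,Q^*)$ consists of an $r$-group $Q$ on which $A$ acts, for some prime $r$, and an $A$-invariant normal subgroup $Q^*$. The pair has \emph{level $j$} if the following holds for every prime $p\neq r$. On each irreducible $\Fb_p[QA]$-module on which $Q^*$ acts non-trivially and $\f$ has degree at most $d$, the operator $\f$ has a period $e$ with density $1/4$ and $k(e)\geq j$.
\end{definition}

If $Q$ is abelian, then its weights on such a module form one $A$-orbit, and the length of this orbit is a period with density $1$.

\begin{definition}
An irreducible $\F_p[QA]$-module $U$ has \emph{type $(e,\beta)$} if, as a module for $x=\f$, the space $U\otimes\Fb_p$ contains a direct sum of at least $\dim U/(4d^2)$ copies of $J(e,\beta)$, and some irreducible $QA$-constituent of $U\otimes\Fb_p$ contains a copy.
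\end{definition}

\begin{lemma}\label{l-type}
Let $(Q,Q^*)$ have level $j$. Let $U$ be an irreducible $\F_p[QA]$-module, $p\neq r$, on which $Q^*$ acts non-trivially and $\f$ has degree at most $d$. Then $U$ has a type $(e,\beta)$ with $k(e)\geq j$.
\end{lemma}

\begin{proof}
The module $U\otimes\Fb_p$ is the direct sum of the Galois conjugates of an irreducible module $V$. Let $e$ be a period on $V$ as in the definition, with subspace $V'$. Then $\f^e$ has degree at most $d/e$ on $V'$. So it has an eigenspace in $V'$ of dimension at least $e\dim V'/d\geq\dim V/(4d)$, say for the eigenvalue $\beta$. This gives as many copies of $J(e,\beta)$ in $V$. Since $\beta$ has at most $d$ Galois conjugates, a proportion of at least $1/d$ of the conjugates of $V$ give the same $\beta$.
\end{proof}

Call two $\F_p[QA]$-modules \emph{unrelated} if no irreducible $Q$-constituent of one occurs in the other or in its dual. The next proposition is the main step.

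\begin{proposition}\label{p-link}
Let $H$ and $P$ be $A$-invariant sections of $G$, where $P$ is a $p$-group on which $HA$ acts. Let $K$ be an $A$-invariant normal subgroup of $H$ such that $Q:=H/K$ is an $r$-group, $r\neq p$. Let $Z\leq Z(P)$ be $A$-invariant and centralized by $H$, and let $P/Z$ be elementary abelian and centralized by $K$.

Let $U_i$, $i\in I$, be pairwise unrelated irreducible $QA$-submodules of $P/Z$ on which $Q$ acts non-trivially. Suppose that they all have the same type $(e,\beta)$, with $\beta\neq1$. Then $P$ contains a pair $(P_0,P^*)$ of level $k(e)+1$ with
$$\prod_{i\in I}|U_i|\leq m^{8md^3}|P^*|^{4d^2}.$$
\end{proposition}

\begin{proof}
\emph{Step 1: the pair.} Let $P_i$ be the preimage of $U_i$ in $P$, and let $P_0:=\prod_iP_i$. The commutator map $U_i\times U_{i'}\to Z$ is $Q$-invariant, so distinct $P_i$ commute. By Lemma~\ref{l-binomial} with $c=1$, and Lemma~\ref{l-abelian} applied to $P_i/P_i'$, there is an $A$-invariant subgroup $P_i^*$ with $P_i'\leq P_i^*\leq P_i$ such that:
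\begin{itemize}
\item its image in $U_i$ has dimension at least $\dim U_i/(4d^2)$;
\item every linear character of $P_i$ that is non-trivial on $P_i^*$ has an $A$-orbit of length divisible by $e|\beta|$.
\end{itemize}

The group $Y:=K/C_K(P)$ embeds in $\Hom(P/Z,Z)$. So it is an $\F_p[QA]$-module, and it is also a section of $G$. Let $Y_i$ be the sum of the irreducible $Q$-submodules of $Y$ that occur in the dual $U_i^*$. The $Y_i$ are $A$-invariant and their sum is direct. Call $i$ \emph{bad} if $\dim U_i\leq4d^3$ and at least one of the following holds:
\begin{enumerate}
\item[(B1)] some $\f$-fixed character of $Z$ is non-trivial on $P_i'$ and trivial on $P_{i'}'$ for all $i'\neq i$;
\item[(B2)] $C_{Y_i}(\f)\neq0$.
\end{enumerate}
There are at most $2m$ bad indices, and if there is one then $p\leq m$. Let $P^*$ be the product of the $P_i^*$ over the indices that are not bad. The stated inequality follows.

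It remains to check the level. Let $V$ be an irreducible $\Fb_q[P_0A]$-module, $q\neq p$, on which $\f$ has degree at most $d$. Fix an index $i$ that is not bad and for which $P_i^*$ acts non-trivially on $V$. Let $\zeta$ be a weight of $Z$ on $V$, with weight space $W$ and $A$-orbit of length $c$. Put $y:=\f^c$. Then $V=W\oplus W\f\oplus\cdots\oplus W\f^{c-1}$, and in particular $c\leq d$.

If $\zeta(P_i')=1$, then $P_i$ acts on $V$ as a central subgroup of $P_0$. Its weights form one $A$-orbit, of length divisible by $e|\beta|$, and we are done. So assume that $\zeta(P_i')\neq1$. By Lemma~\ref{l-period}(b), it suffices to find a period $e'$ of $y$ on $W$, with density $1/4$, such that
\begin{equation}\label{e-goal}
k(ce')\geq k(e)+1.
\end{equation}

\emph{Step 2: reduction to the exceptional cases.} The character $\zeta$ defines a $Q\langle y\rangle$-invariant alternating form on each $U_{i'}$. By Clifford's theorem $U_{i'}$ is a semisimple $Q\langle y\rangle$-module, so the radical of this form has an invariant complement $S^{(i')}$. Let $S$ be the orthogonal sum of the $S^{(i')}$, and let $E$ be the group induced on $W$ by the preimage of $S$. We are now in the setting of Section~\ref{s-extra}.

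Suppose that $S^{(i')}\neq0$. The radicals of the $c$ conjugates of $\zeta$ on $U_{i'}$ intersect in a proper $QA$-submodule, that is, trivially. So we have an embedding
\begin{equation}\label{e-embed}
U_{i'}\hookrightarrow\bigoplus_{a=0}^{c-1}U_{i'}/\operatorname{rad}(\zeta^{\f^a}),
\end{equation}
in which each summand is isomorphic to $S^{(i')}$ as a $\langle y\rangle$-module. Take $c_0,e_1,\beta_1,b,\nu$ from Lemma~\ref{l-binomial}. Then $y$ has the same minimal polynomial on $S^{(i')}$ as on $U_{i'}$, and it is divisible by $x^{e_1}-\beta_1$. Moreover,
\begin{equation}\label{e-rank}
c\cdot\rk_{\nu,b}(S^{(i')})\geq\rk_{\nu,b}(U_{i'})\geq\max\{c_0,\ \dim U_{i'}/(4d^2)\}.
\end{equation}

If Proposition~\ref{p-weil} gives the period $e'=b|\nu|$, then $ce'$ is divisible by $e|\beta|$, and \eqref{e-goal} holds. So assume that we are in an exceptional case. Then $\nu$ is self-dual and $\rk_{\nu,b}(S)=1$. By \eqref{e-rank}, we have $S=S^{(i)}$ and $\dim U_i\leq4d^3$. Since $i$ is not bad, both (B1) and (B2) fail. Write $U:=U_i$.

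\emph{Step 3: $c$ does not divide $e$.} The character $\zeta_0:=\prod_{a=0}^{c-1}\zeta^{\f^a}$ is fixed by $\f$. It is trivial on $P_{i'}'$ for all $i'\neq i$, because $S^{(i')}=0$. As (B1) fails, it is also trivial on $P_i'$. Regard the right side $\hat S$ of \eqref{e-embed} as an orthogonal sum of non-degenerate spaces. Its form restricts on $U$ to the form of $\zeta_0$, so $U$ is totally isotropic in $\hat S$. Thus $U\leq U^\perp$ and $\hat S/U^\perp\cong U^*$. Since $\nu$ is self-dual, $U$ and $U^*$ have the same $\rk_{\nu,b}$. Superadditivity gives
$$c=\rk_{\nu,b}(\hat S)\geq2\rk_{\nu,b}(U)\geq2c_0.$$
So $c\neq\gcd(e,c)$, as claimed.

It follows that $ce_1=\lcm(c,e)$ is a proper multiple of $e$. Hence any period $e'$ with $k(e')\geq k(e_1)$ satisfies \eqref{e-goal}. If $\beta_1\neq1$, then the last sentence of Proposition~\ref{p-weil} provides one, because $b|\nu|=e_1|\beta_1|$. So assume that $\beta_1=1$. Then $e_1=b|\nu|$, and $x^{e_1}-1$ divides the minimal polynomial of $y$ on $S$. We show that $e_1$ is a period. Let $W=W_1\otimes W_2$ be the decomposition (F3) for $S=S_\nu\perp S_\nu^\perp$.

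\emph{Step 4: $p$ is odd.} We are in case (E1), so $e_1=|\nu|$ is even and at least $4$. Then $-1$ is an eigenvalue of $y$ on $S_\nu^\perp$, and its generalized eigenspace has even dimension. By Proposition~\ref{p-weil}, $y_2$ has period $2$. By Lemma~\ref{l-hh}, $y_1^2$ has period $e_1/2$. Both densities are $1/2$, and Lemma~\ref{l-period}(c) applies.

\emph{Step 5: $p=2$ forces $b\geq2$.} Suppose that $b=1$, so that $\nu$ is a simple eigenvalue of $y$ on $S$. Some irreducible $QA$-constituent of $U\otimes\Fb_2$ contains $J(e,\beta)$. Its irreducible $Q\langle y\rangle$-constituents are conjugate under $A$, so $y$ has the eigenvalues $\nu$ and $\nu^{-1}$ on each of them. By \eqref{e-embed}, one of them, say $T$, occurs in $S\otimes\Fb_2$. Then $T^*$ occurs there too and also has the eigenvalue $\nu$. Hence $T\cong T^*$.

The group $Q$ has odd order and no non-zero fixed points on $U$. So no irreducible $Q$-constituent of $T$ is self-dual, and $T$ has an even number of homogeneous $Q$-components. As $y$ permutes them cyclically, its minimal polynomial on $T$ is a polynomial in $x^2$, and therefore a square. This contradicts the simplicity of $\nu$.

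\emph{Step 6: $p=2$.} Let $N$ be the order of $y$ on $S$, which is also its order on $U$. We claim that $\psi:=y^N$ centralizes $E$. Let $Z_0$ be the intersection of the kernels of the conjugates of $\zeta$. The automorphisms of $P_i/Z_0$ that centralize $U$ and $Z/Z_0$ form the group $\mathcal H:=\Hom(U,Z/Z_0)$, and $\psi$ acts as one of them. As a $Q$-module, $\mathcal H$ is a sum of copies of $U^*$. So $K$ induces a submodule $Y^\circ$ of $\mathcal H$ that is a $QA$-quotient of $Y_i$.

For $u\in H$, the commutator $[\psi,u]$ lies in $H$ and acts as an element of $\mathcal H$. Since $H/K$ has odd order, it acts as an element of $Y^\circ$. So $Q$ fixes the image of $\psi$ in $\mathcal H/Y^\circ$, and therefore $\psi$ acts as an element of $Y^\circ$. This element is fixed by $\f$. But (B2) fails, so $\f$ has no eigenvalue $1$ on $Y_i$. Thus $\psi$ centralizes $P_i/Z_0$, which proves the claim.

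If the $2$-part of $N$ exceeds $b$, then some eigenvalue $\nu'$ of $y$ on $S$ has a Jordan block of size greater than $b$. So $\rk_{\nu',b}(S)\geq2$ and $S_{\nu'}\leq S_\nu^\perp$, and Proposition~\ref{p-weil} gives $y_2$ the period $b$. Otherwise $y^b$ centralizes the preimage of $S_1$ in $E$, because $y$ acts on it as a $2$-element and $y^N$ acts trivially. Then Lemma~\ref{l-two} gives the period $b$ to $y$ if $\nu=1$, and to $y_2$ if $\nu\neq1$.

This finishes the proof if $\nu=1$. If $\nu\neq1$, then $\rk_{\nu,1}(S_\nu)\geq b\geq2$, so $y_1$ has the odd period $|\nu|$ by Proposition~\ref{p-weil}. By Lemma~\ref{l-period}(a),(c), $y$ has period $b|\nu|=e_1$ with density $1/4$.
\end{proof}

We now place these pairs in the Fitting series. Put $N_i:=F_i(G)/F_{i-1}(G)$. For each prime $p$, fix a critical subgroup $D=D_{i,p}$ of $O_p(N_i)$ \cite[Theorem~5.3.11]{gor}. It is characteristic, it contains its centralizer in $O_p(N_i)$, and no non-trivial $p'$-automorphism of $O_p(N_i)$ centralizes it. The quotient $D/Z(D)$ is elementary abelian and is centralized by $N_i$. Put $X_{i,p}:=\Omega_1(Z(D_{i,p}))$.

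The group $N_{i+1}$ acts on the chief factors of $GA$ in $X_{i,p}$. Let $T_{i+1,r}$ be the kernel of $O_r(N_{i+1})$ on all these factors, for all $p\neq r$. By coprime action, an $r$-element of $F_{i+1}(G)/F_{i-1}(G)$ maps into $T_{i+1,r}$ exactly when it centralizes all $Z(D_{i,p})$ with $p\neq r$. So $T_{i+1,r}$ is a characteristic section. We also put $T_{1,r}:=O_r(N_1)$.

\begin{definition}
The \emph{halves} of $N_i$ are the groups $T_{i,r}$ and $O_r(N_i)/T_{i,r}$, for all primes $r$. Let $\tau(i,j)$ be the largest order of $Q^*$ among the pairs $(Q,Q^*)$ of level $j$ in which $Q$ is an $A$-invariant subgroup of a half of $N_i$. For $\tau\geq1$, define
$$B(\tau):=(\Delta!)^{2\Delta},\qquad\text{where }\Delta:=(m^{2md}\tau)^{4d^4}.$$
\end{definition}

\begin{lemma}\label{l-step}
For $i,j\geq1$ we have $\tau(i+1,j)\leq B(\tau(i,j+1))$. If $j\geq h$, then $\tau(i+1,j)\leq B(1)$.
\end{lemma}

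\begin{proof}
Let $(Q,Q^*)$ be a pair of level $j$ in a half of $N_{i+1}$, with $Q$ an $r$-group, and put $\tau:=\tau(i,j+1)$. For each $p\neq r$ we construct two families of irreducible $\F_p[QA]$-modules that are not centralized by $Q^*$. The members of one family will be distinct factors of an $A$-invariant series of one elementary abelian section $X$ of $G$, on which $\f$ has degree at most $d$. The group $Q^*$ will act faithfully on the sum of all members of all families.

By Lemma~\ref{l-type}, we can assign to each member a type $(e,\beta)$ with $k(e)\geq j$. At most $d^2$ types occur in one family, since $e\leq d$ and $\beta$ is an eigenvalue of $\f^e$ on $X$. We will show that the members $U$ of one family with one type satisfy
\begin{equation}\label{e-family}
\prod|U|\leq m^{8md^3}\tau^{4d^2}.
\end{equation}
Then the product of the orders in each family is at most $\Delta$, and the families are empty for $p>\Delta$. Hence $|Q^*|\leq B(\tau)$.

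For $\beta=1$, the generalized fixed space of $\f$ on $X$ has dimension at least $\sum\dim U/(4d^2)$ and order at most $m^d$. So \eqref{e-family} holds even without the factor involving $\tau$. If $\beta\neq1$, then $e\leq d$ and $e|\beta|$ divides $|\f|$, so that $k(e)<h$. Thus the second claim will follow as well. We now construct the families and prove \eqref{e-family} for $\beta\neq1$.

Suppose first that $Q\leq O_r(N_{i+1})/T_{i+1,r}$. Let $X$ be $X_{i,p}\cap T_{i,p}$ or $X_{i,p}T_{i,p}/T_{i,p}$. Refine a $GA$-chief series of $X$ to a series with $QA$-irreducible factors, and take as a family those factors that are not centralized by $Q^*$. Faithfulness follows from the definition of $T_{i+1,r}$ and coprimeness. Given a type with $\beta\neq1$, Lemmas~\ref{l-binomial} and~\ref{l-abelian} and superadditivity give a pair $(X,X^*)$ of level $j+1$ with $\dim X^*\geq\sum\dim U/(4d^2)$. Since $X$ lies in a half of $N_i$, this gives \eqref{e-family}.

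Suppose next that $Q\leq T_{i+1,r}$. Let $H$ be generated by the $r$-elements of the preimage of $Q$ in $G/F_{i-1}(G)$, and put $K:=H\cap N_i$. Then $H/K=Q$, and $H$ centralizes $Z(D_{i,p})$ for all $p\neq r$. The centralizer of $O_{r'}(N_i)$ in the preimage of $O_r(N_{i+1})$ is a nilpotent normal subgroup of $G/F_{i-1}(G)$, so it lies in $N_i$. Hence $Q$ acts faithfully on the sum of the modules $D_{i,p}/Z(D_{i,p})$ with $p\neq r$.

Let $P$ be $D_{i,p}\cap T_{i,p}$ or $D_{i,p}T_{i,p}/T_{i,p}$. Let $Z$ be the intersection of $Z(D_{i,p})$ with $P$ or its image in $P$, respectively, and put $X:=P/Z$. These two modules $X$ are a submodule of $D_{i,p}/Z(D_{i,p})$ and the corresponding quotient. Take a maximal family of pairwise unrelated irreducible $QA$-submodules of $X$ that are not centralized by $Q^*$. Every irreducible $Q$-constituent of $X$ occurs in an irreducible $QA$-submodule. So it is centralized by $Q^*$, or it occurs in a member of the family or in the dual of one. This gives faithfulness, and Proposition~\ref{p-link} gives \eqref{e-family}.
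\end{proof}

\begin{lemma}\label{l-top}
The index $|G:F_{i-1}(G)|$ is bounded in terms of $d$ and $\mu:=m\cdot\tau(i,1)$. It equals $1$ if $\mu=1$.
\end{lemma}

\begin{proof}
Let $D$ be a critical subgroup of a half of $N_i$, say an $r$-group. Let $M$ be maximal among the abelian $A$-invariant subgroups of $D$ that contain $Z(D)$. The pair $(M,[M,\f])$ has level $1$, so $|M|\leq\mu$.

The derived group $D'\leq M$ is elementary abelian, say of rank $\rho$. Take a complement to $M/Z(D)$ in the vector space $C_D(M)/Z(D)$. The conditions $[v,v^{\f^a}]=1$ for $1\leq a<d$ are $(d-1)\rho$ quadratic equations on this complement. They have no non-zero solution $v$, since otherwise $M$ and the elements $v^{\f^a}$, $0\leq a<d$, would generate a larger abelian invariant subgroup. By the Chevalley--Warning theorem, $|C_D(M):M|\leq r^{2(d-1)\rho}\leq\mu^{2d}$. Hence $|D|\leq\mu!\cdot\mu^{2d+1}$.

The half has order at most $|D|!$, and it is trivial for $r>\mu$. This bounds $|N_i|$. Finally $|G:F_{i-1}(G)|\leq|N_i|!$, because $N_i$ contains its centralizer in $G/F_{i-1}(G)$.
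\end{proof}

\begin{proposition}\label{p-soluble}
Let $\f$ be an automorphism of a finite soluble group $G$, of degree at most $d$ and with at most $m$ fixed points. Then $|G:F_h(G)|$ is $(d,m)$-bounded, and it equals $1$ if $m=1$.
\end{proposition}

\begin{proof}
If $h=0$, then $\f=1$ and $|G|\leq m$. Otherwise Lemma~\ref{l-step} gives $\tau(2,h)\leq B(1)$, then $\tau(3,h-1)\leq B(B(1))$, and so on. After $h\leq\log_2d+1$ steps we have a bound for $\tau(h+1,1)$, which is $1$ if $m=1$. Now apply Lemma~\ref{l-top} with $i=h+1$.
\end{proof}

\section{The coprime case}\label{s-coprime}

In this section $G$ is soluble and $\gcd(|G|,|\f|)=1$. We write $\tot$ for Euler's function. We use Glauberman's lemma: if $G$ is transitive on a $GA$-set, then every subgroup $A_1\leq A$ has fixed points, and $C_G(A_1)$ is transitive on them.

\begin{lemma}\label{l-euler}
Let $V$ be an irreducible $\Fb_p[GA]$-module with $p\nmid|A|$, and let $N$ be the order of $\f$ on $G/C_G(V)$. Then $\f$ has at least $\tot(N)$ distinct eigenvalues on $V$.
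\end{lemma}

\begin{proof}
We assume that $G$ is faithful and use induction on $\dim V$. Suppose first that $V=\bigoplus_{\omega\in\Omega}V_\omega$ is imprimitive, with $GA$ primitive on $\Omega$. Either $G$ acts trivially on $\Omega$, or $G$ is transitive. In the second case $A$ fixes a point $\omega_0$, and $\Omega$ is a vector space with origin $\omega_0$ on which $A$ acts linearly. In the first case let $\omega_0$ be any point. Let $n_1$ be the order of $\f$ on $\Omega$, and put $A_1:=\langle\f^{n_1}\rangle$. In both cases $\f$ has an orbit of length $n_1$, the group $C_{GA}(A_1)$ is transitive on $\Omega$, and $G=C_G(A_1)G_0$, where $G_0$ is the stabilizer of $\omega_0$ in $G$.

Let $n_2$ be the order of $\f^{n_1}$ on $G_0/C_{G_0}(V_{\omega_0})$. The irreducible $G_0A_1$-summands of $V_{\omega_0}$ are conjugate under $A$. By induction, $\f^{n_1}$ has at least $\tot(n_2)$ eigenvalues on $V_{\omega_0}$, and hence on every $V_\omega$. So $\f$ has at least $n_1\tot(n_2)\geq\tot(n_1n_2)$ eigenvalues. The normal subgroup $[G,\f^{n_1n_2}]=[G_0,\f^{n_1n_2}]$ of $GA$ centralizes $V_{\omega_0}$, so it is trivial. Thus $N$ divides $n_1n_2$, and we are done.

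Suppose next that $V$ is primitive. Then each $O_r(G)$ is a group $E$ as in Section~\ref{s-extra} (see \cite[\S1]{man-wol}), and by coprimeness $\f$ has order $N$ on $F_1(G)/Z(F_1(G))$. Apply (F3) to the components $S_\nu+S_{\nu^{-1}}$, for all $r$ and all eigenvalues $\nu\neq1$. The orders $|\nu|$ have least common multiple $N$. By Proposition~\ref{p-weil} and Lemma~\ref{l-hh}, the eigenvalues on the tensor factor belonging to $\nu$ include a set $Y$ that is a coset of the $|\nu|$-th roots of unity with at most one point removed.

Let $X$ be a set of at least $\tot(a)$ elements in one coset of the $a$-th roots of unity. The set $Y$ meets $|\nu|/\gcd(a,|\nu|)$ such cosets if $\gcd(a,|\nu|)>1$, and at least $|\nu|-1$ of them otherwise. In both cases $|XY|\geq\tot(\lcm(a,|\nu|))$. Multiplying the sets $Y$ one at a time gives the claim.
\end{proof}

\begin{proposition}\label{p-coprime}
If $\f$ has degree at most $d$, then $G$ has Fitting height at most $2\lfloor\log_2d\rfloor+h_0+3$, where $h_0$ is the Fitting height of $C_G(\f)$.
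\end{proposition}

\begin{proof}
Refine a characteristic series with elementary abelian factors to a $GA$-chief series of $G$. Let $U$ be one of its factors, and let $N$ be the order of $\f$ on $G/C_G(U)$. Lemma~\ref{l-euler}, applied to an irreducible constituent of $U\otimes\Fb_p$, gives $2^{k(N)-1}\leq\tot(N)\leq d$. By Turull's theorem \cite{tur}, the Fitting height of $G/C_G(U)$ is at most $2k(N)+h_0\leq2\lfloor\log_2d\rfloor+2+h_0$. The subgroups $C_G(U)$ intersect in $F_1(G)$.
\end{proof}

\section{The simple case}\label{s-simple}

As in \cite{moe}, we evaluate the identity on a root subgroup. Without coprimeness, however, the automorphism need not normalize any such subgroup, and a different argument is needed. We use the classification and the following result.

\begin{theorem}[Hartley \cite{har}]\label{t-har}
A finite non-abelian simple group that has an automorphism of order $n$ with at most $m$ fixed points has $(n,m)$-bounded order.
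\end{theorem}

\begin{proposition}\label{p-simple}
Let $\psi$ be an automorphism of a finite non-abelian simple group $S$ with at most $m$ fixed points. Suppose that, for every prime $p$, it has an ordered identity of degree at most $d$ that is non-zero modulo $p$. Then $|S|$ is $(d,m)$-bounded.
\end{proposition}

\begin{proof}
If $\psi^o$ is inner, then it is induced by an element of $C_S(\psi)$, so $|\psi|\leq om$. By Theorem~\ref{t-har}, it therefore suffices to bound the order of $\psi$ in $\operatorname{Out}(S)$. So we may assume that $S=O^{p'}(\bG^\sigma)$, where $\bG$ is a simple adjoint algebraic group over $\Fb_p$ in its adjoint representation, and $\sigma$ is a standard Steinberg endomorphism. By \cite[Section~2.5]{gls}, $\psi$ extends to $\bG$ as the product of conjugation by an element of $\bG^\sigma$ and a standard field-graph automorphism $\psi_0$ that commutes with $\sigma$. Here $\psi_0$ may involve the special isogeny in types $B_2$, $F_4$, $G_2$.

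Let $\F_q$, with $q=p^n$, be the field that parametrizes the centre of a long root subgroup of $S$. By \cite[Section~2.4]{gls}, there is a homomorphism $u:(\F_q,+)\to S$ of the form $u(t)=x_\alpha(\kappa t)$, with $\alpha$ long and $\kappa\neq0$. For the Suzuki and Ree groups, it has instead the form $u(t)=x_\alpha(\pm t)x_{\alpha'}(\pm t^{p^c})$, with $\alpha$ long and $\alpha'$ short.

We claim that the order $o_1$ of $\psi_0$ on $S$ is $d$-bounded. Since $o_1\leq6n$, we may suppose for a contradiction that $o_1>6d$ and $q>(6d+6)^{2d+2}$. Evaluate an identity $\sum a_ix^i$ that is non-zero modulo $p$ at $u(t)$, and omit the trivial terms with $p\mid a_i$. We obtain a non-empty product of at most $2d+2$ factors
$$x_\gamma(\kappa't^{p^c})^{g},\qquad \kappa'\neq0,\quad c\in\Z/n\Z,\quad g\in\bG,$$
with $\gamma,\kappa',c,g$ independent of $t$. The product equals $1$ for all $t\in\F_q$.

Two factors with roots of the same length have different $c$. Otherwise some $\psi_0^i$ with $1\leq i\leq d$ would act trivially on $\F_q$ and preserve root lengths, and so its sixth power would be trivial on $S$. The residues $c$ leave a gap of length at least $n/(2d+2)$ in $\Z/n\Z$. After replacing $t$ by a suitable $t^{p^{c'}}$, we may assume that all $c$ lie in $[0,n-n/(2d+2)]$ and that the smallest is $0$.

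Now $x_\gamma(s)=1+sX_\gamma+\cdots$ is a matrix polynomial of degree at most $3$, with $X_\gamma\neq0$. So our product is a matrix polynomial in $t$ of degree at most $(6d+6)q^{1-1/(2d+2)}<q$, and it is therefore constant. But its coefficient of $t$ is a non-zero multiple of a conjugate of some $X_\gamma$, or a sum of two such terms with one long and one short root. The second case arises only if there is a special isogeny, whose differential kills the short term and not the long one. So the coefficient is non-zero. This contradiction proves the claim.

It remains to bound $|\bG^\sigma:S|$. This index is at most $4$ unless $\bG=\operatorname{PGL}_l$, in which case it is $\gcd(l,q\pm1)$. In that case, let $\psi_0$ act on $\F_q$ as $t\mapsto t^{p^a}$, and put $n_0:=\gcd(a,n)$ and $q_0:=p^{n_0}$. Then $n/n_0\leq o_1$. If $q_0=2$, then $q$ is bounded and we are done. So let $q_0\geq3$.

By the Euclidean algorithm, the abelian group $\langle\psi,\sigma\rangle$ of abstract automorphisms of $\bG$ is generated by an algebraic automorphism $\delta$ and a Frobenius map $\sigma_0$ for an $\F_{q_0}$-structure. The automorphism $\delta$ stabilizes a Borel subgroup $\mathbf B$ \cite[7.2]{ste}, and it fixes a subtorus of dimension at least $\lfloor l/2\rfloor$ in $\mathbf B/R_u(\mathbf B)$. So the set $\{v^{-1}v^\delta:v\in\mathbf B\}$ has codimension at least $\lfloor l/2\rfloor$ in $\mathbf B$. Hence $\mathbf C:=C_{\bG}(\delta)^\circ$ has dimension at least $\lfloor l/2\rfloor$. A connected linear algebraic group over $\F_{q_0}$ of dimension $D$ has at least $(q_0-1)^D$ rational points. Since $\mathbf C^{\sigma_0}\leq C_{\bG^\sigma}(\psi)$, we obtain $2^{\lfloor l/2\rfloor}\leq lm$. This bounds $l$.
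\end{proof}

\section{The ``semi-simple'' case}\label{s-semi}

We adapt the reduction in \cite{moe} to the simple factors. It uses Rowley's theorem \cite{row} that a finite group with a fixed-point-free automorphism is soluble.

\begin{proposition}\label{p-index}
Let $\f$ be an automorphism of a finite group $G$ with at most $m$ fixed points and a primitive ordered identity of degree $d$. Then the soluble radical of $G$ has $(d,m)$-bounded index.
\end{proposition}

\begin{proof}
We may assume that the radical is trivial. Then $G$ embeds in the automorphism group of its socle, so it suffices to bound the socle. Each $\f$-orbit of simple factors contributes a non-trivial fixed point, so there are at most $\log_2m$ orbits.

Let $S_0,\ldots,S_{c-1}$ be one orbit, and let $\psi$ be the restriction of $\f^c$ to $S_0$. Its fixed points correspond to those of $\f$ on $S_0\times\cdots\times S_{c-1}$, so there are at most $m$ of them. Evaluate the identity $\sum a_ix^i$ on $S_0$ and take components. This shows that each $f_j(x):=\sum_ia_{j+ci}x^i$, for $0\leq j<c$, is an ordered identity of $\psi$. If $c>d$, then every $a_i$ annihilates $S_0$, contrary to primitivity. So $c\leq d$. It may happen that no $f_j$ is primitive, but for every prime $p$ some $f_j$ is non-zero modulo $p$. Proposition~\ref{p-simple} therefore bounds $|S_0|$.
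\end{proof}

\section{Proof of the main theorem}

\begin{proof}[Proof of the Main Theorem]
The automorphism has degree at most $d$ on the soluble radical $R$, and $F_h(G)=F_h(R)$. Propositions~\ref{p-index} and~\ref{p-soluble} bound $|G:R|$ and $|R:F_h(R)|$, which gives (a). If $m=1$, then $G=R$ by \cite{row}, and Proposition~\ref{p-soluble} gives (b). Part (c) is Proposition~\ref{p-coprime} applied to $R$.
\end{proof}

Primitivity cannot be omitted from (a), and coprimeness cannot be omitted from (c); see the examples in \cite{moe} and \cite{tho}. The following standard construction gives the sharpness claims of the introduction.

\begin{example}
Let $n=\ell_1\cdots\ell_h$ with primes $\ell_i$, and put $e_i:=\ell_1\cdots\ell_{i-1}$. Let $A=\langle\f\rangle$ have order $n$, and choose distinct primes $p_1,\ldots,p_h\equiv1\pmod n$. Start with $G_0:=1$, and suppose that $\f^{e_i}$ centralizes $G_{i-1}$. Let $V_i$ be the $\F_{p_i}[G_{i-1}A]$-module induced from a linear character of order $\ell_i$ of the central subgroup $\langle\f^{e_i}\rangle$, and put $G_i:=V_i\rtimes G_{i-1}$. Then $G_{i-1}$ is faithful on $V_i$, and $\f^{e_i}$ acts on $V_i$ as a scalar of order $\ell_i$.

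So $G_h$ has Fitting height $h=k(n)$, and $\f$ is fixed-point-free on it, of order $n$ and of degree at most $e_h$. The same holds for the direct powers of $G_h$, in which the index of $F_{h-1}$ is unbounded. Hence $k(n)$ cannot be lowered in the corollary.

Now take $n=2^h$. The degree is at most $2^{h-1}$, so $\lfloor\log_2d\rfloor+1$ cannot be lowered in Proposition~\ref{p-soluble} for any $d$. Every element of these groups has the form $g^{-1}g^\f$, so $1+x+\cdots+x^{n-1}$ and its multiples by powers of $x$ are ordered identities. Hence, in parts (a) and (b) of the Main Theorem, $\lfloor\log_2d\rfloor+1$ cannot be replaced by anything smaller than $\lfloor\log_2(d+1)\rfloor$.
\end{example}

\end{document}
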